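\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cay}{{\rm Cay}}

\begin{document}

\title[Strongly regular cyclotomic schemes]
{Finiteness of the sporadic strongly regular cyclotomic association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, with finitely many exceptions, a strongly regular Cayley graph on a finite field whose connection set is a multiplicative subgroup is a subfield example or a semi-primitive example. This is the Schmidt--White conjecture on two-weight irreducible cyclic codes, apart from the exact list of exceptions. In particular, only finitely many primitive cyclotomic schemes are counterexamples to A. V. Ivanov's conjecture.
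\end{abstract}

\maketitle

\section{Introduction}

This paper takes up the classification problem behind \cite{FWX}. For the basic theory of association schemes and strongly regular graphs, see \cite{BCN}. Let $q$ be a power of a prime $p$, let $\gamma$ be a primitive element of $\F_q$, and let $N>1$ divide $q-1$. Put $C_i=\gamma^i\langle\gamma^N\rangle$ and assume $-1\in C_0$. The isomorphic graphs $\Cay(\F_q,C_i)$, $i\in\Z_N$, are the nontrivial relations of the {\it cyclotomic scheme} of class $N$ over $\F_q$. Their restricted eigenvalues are the Gauss periods
$$\eta_i=\sum_{x\in C_i}e({\rm Tr}(x)/p),\qquad e(x)=e^{2\pi ix}.$$
So they are strongly regular exactly when the $\eta_i$ take two values.

This happens when $C_0\cup\{0\}$ is a subfield, and in the {\it semi-primitive} case, where $-1$ is a power of $p$ modulo $N$. We call $(q,N)$ {\it sporadic} if $\Cay(\F_q,C_0)$ is strongly regular and of neither type. Schmidt and White \cite{SW} listed eleven sporadic pairs, with
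$$N=11,\ 19,\ 35,\ 37,\ 43,\ 67,\ 107,\ 133,\ 163,\ 323,\ 499,$$
and conjectured that there are no others. They stated this as a classification of two-weight irreducible cyclic codes, and proved it under the generalized Riemann hypothesis when $\langle p\rangle$ has index 2 in $\Z_N^*$. For index 2 and $N$ prime, Aubry and Langevin \cite{AL} removed that hypothesis, with at most one exception. See \cite{MWX} for a survey, and \cite{FHLX,PV} for recent work in which the conjecture appears.

A. V. Ivanov conjectured that a scheme whose nontrivial relations are all strongly regular is amorphic. Primitive counterexamples were found by Van Dam \cite{vD} and by Ikuta and Munemasa \cite{IM}. Feng, Wu and Xiang \cite{FWX} then built twelve infinite families, each starting from a subfield or sporadic pair of index 2. By Baumert, Mills and Ward \cite{BMW}, a cyclotomic scheme is amorphic if and only if it is semi-primitive. Hence a primitive cyclotomic scheme can be a counterexample only if $(q,N)$ is sporadic.

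Our aim is the following theorem, which is unconditional and puts no restriction on $p$, on $N$, or on the index of $\langle p\rangle$.

\begin{thm}\label{main}
There are only finitely many sporadic pairs $(q,N)$.
\end{thm}

\begin{cor}
Ivanov's conjecture holds for all but finitely many primitive cyclotomic schemes.
\end{cor}

The proof is not effective, and it does not show that the list of eleven is complete.

Stickelberger's theorem shows that, for a sporadic pair, a sum of fractional parts over $H=\langle p\rangle\le\Z_N^*$ is unusually small. We try to make this sum large by prescribing nearly $\log_pN$ of its terms, as in information set decoding \cite{Pr}. Only short additive relations in $H$ can prevent this. If $|H|/\log_pN$ is large, we show that one short relation forces such relations to be rare, so that a random choice of terms avoids them. Otherwise a short relation must come from a cyclotomic identity, and this contradicts the parameters of the graph. We begin with the Gauss sums.

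\section{Gauss sums}

Let $(q,N)$ be sporadic, $H=\langle p\rangle\le\Z_N^*$, $f=|H|$ and $q=p^{sf}$. Thus $-1\notin H$. Let $\psi(x)=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\psi(x)=0$ for $x\in\Z$. Define the odd function
$$S(a)=\sum_{h\in H}\psi(ah/N),\qquad a\in\Z_N.$$
By Stickelberger's theorem \cite[Chapter 11]{BEW}, the numbers $s(S(a)+f/2)$, $a\ne0$, are the $p$-adic valuations of the Gauss sums $\sum_i\chi(\gamma^i)\eta_i$, where $\chi\ne1=\chi^N$. The first two parts of the next lemma are due to Schmidt and White \cite{SW}.

\begin{lem}\label{par}
There are integers $t,\lambda\ge1$ and $r\ge2$ such that, with $n=p^t$:
\begin{enumerate}
\item $|S(a)|\le t/2$ for all $a$;
\item $(r-1)N=r^2n-1$, $n-1=\lambda(r-1)$, $r\in\pm H$, and $r$ is not a power of $p$;
\item if $N'\mid N$ and $-1$ is a power of $p$ modulo $N'$, then $N'\le r\sqrt n+1$.
\end{enumerate}
\end{lem}

\begin{proof}
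As $N>2$, the graph is not a conference graph, so the $\eta_i$ are integers. Since $p\nmid N$, one of their two level sets $D\subset\Z_N$ has size $k$ prime to $p$. Each Gauss sum is a character sum of $D$ times the difference of the two values, and has modulus $\sqrt q$. So that difference is $\pm p^\theta$, and Parseval's identity gives $k(N-k)=n(N-1)$, where $n=p^t$ and $t=sf-2\theta\ge0$. If $t=0$, all periods but one are equal, so the scheme is amorphic, contrary to \cite{BMW}. Hence $t\ge1$. The Gauss sums are divisible by $p^\theta$, so $s|S|\le t/2$.

Now $k\mid N-1$. Put $r=(N-1)/k$ and $\lambda=k-n$. Then $N-k=rn$, which gives $r\ge2$ and the identities in (2). From $\sum\eta_i=-1$ we get $kp^\theta\equiv\pm1$, so $r\equiv\pm p^\theta\pmod N$. If $r=p^\rho$, then $n=r^j$, $N=(r^{j+2}-1)/(r-1)$, $f=(j+2)\rho$ and $S(1)=\rho-f/2=-t/2$. Then $s=1$ and $C_0=\F_r^*$, which is excluded.

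In (3) we may assume $N'>2$. Then $f$ and $t$ are even, and $r\sqrt n\equiv\pm p^{sf/2}\equiv\pm1\pmod{N'}$.
\end{proof}

Since $p<N$, $s\le t/(2\max|S|)$ and $S\ne0$ (or simply since $N$ and $p$ determine $\max|S|=t/2s$), each $N$ occurs in finitely many sporadic pairs. Here $s\max|S|=t/2$ because the characteristic function of $D$ is not constant modulo $p$. We assume from now on that there is a sequence of sporadic pairs with $N\to\infty$, and pass to subsequences freely. Put
$$L=\log_pN,\qquad\rho=\log_pr,\qquad\kappa=f/L>1.$$
We have $r\le n$ and $rn<N<2rn$. The integers $r^ip^j$ with $0\le i<L/3\rho$ and $0\le j<L/3$ are distinct elements of $\pm H$. Hence
\begin{equation}\label{basic}
t+\rho<L\le3t,\qquad r\sqrt n\le N^{3/4},\qquad\rho\ge L/(18\kappa).
\end{equation}

We use three classical results. A set is {\it dissociated} if its subset sums are distinct.

\begin{thm}\label{cl}
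\begin{enumerate}
\item {\rm(Davenport \cite{Da})} For each $A>0$, uniformly in $x$,
$$\sum_{d\le M}\frac{\mu(d)}d\psi(dx)=-\frac{\sin2\pi x}\pi+O_A((\log M)^{-A}).$$
\item {\rm(Vaaler \cite{Va})} There is a trigonometric polynomial $\psi_M$ of degree at most $M$ with $|\psi-\psi_M|\le F_M/(2M+2)$, where $F_M$ is the Fej\'er kernel of degree $M$.
\item {\rm(Rudin \cite{Ru})} A sum of $d$ dissociated characters has $L^u$ norm $O(\sqrt{ud})$ for $u\ge2$.
\end{enumerate}
\end{thm}

Part (1) with $\log M=f^{1/6}$ and $A=6$ gives $\sum_h\sin(2\pi ah/N)\ll tf^{1/6}$. The left side has mean square $f/2$, so
\begin{equation}\label{fL}
f\ll L^3.
\end{equation}
Bell and Bober \cite{BB} use M\"obius inversion similarly. The next lemma, used with Riesz products, is a device in the spirit of M\'ela \cite{Me}.

\begin{lem}\label{markov}
Let $P=\sum a_jz^j$ be a polynomial with $|P|\le T$ on $[0,1]$ and $|a_j|\le2^jB$, where $B\ge2T$. Then $|a_j|\le T(C\log(B/T))^{2j}$ for $j\ge1$, with $C$ absolute.
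\end{lem}

\begin{proof}
Let $m=\lceil\log_2(B/T)\rceil$. The terms of degree at most $m$ have sum bounded by $2T$ on $[0,\frac14]$. Iterating Markov's inequality gives $|a_j|\le2T(8m^2)^j$ for $j\le m$. For $j>m$ we have $|a_j|\le4^jT$.
\end{proof}

\section{Additive relations among the powers of $p$}

In this section, except in Lemma~\ref{model}, we assume $f\to\infty$. Put $\cL=\log f$ and $\Lambda=\log\cL$. By \eqref{fL}, $N$ exceeds every fixed power of $f$.

\subsection{Elements of small height}

The Fourier coefficients of $a\mapsto\psi(a/N)$ on $\Z_N$ are $\hat\psi(0)=0$ and $\hat\psi(c)=\frac i{2N}\cot\frac{\pi c}N$. For $0<|c|\le N/2$ this is $\frac i{2\pi c}+O(1/N)$, and it is $O(1/|c|)$. Also $\hat S(m)=\sum_h\hat\psi(mh)$, and for every set $\Sigma$ of residues and $h\in H$,
\begin{equation}\label{wiener}
\sum_{m\in\Sigma}|\hat\psi(mh)|\ll\log(2+|\Sigma|).
\end{equation}

Let $\cS$ be the set of $h\in H$ with $vh\equiv u\pmod N$ for some integers $0<|u|,|v|\le N^{1/\Lambda^2}$. The {\it fraction} $u/v$ is determined by $h$. Let $\nu\le f$ be the number of these fractions up to multiplication by powers of $p$.

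\begin{lem}\label{coef}
There is an integer $m_0$ prime to $N$ with $|m_0|\le f^2$ and $|\hat S(m_0)|\gg1/\log2\nu$.
\end{lem}

\begin{proof}
Let $M=(C\nu)^2$. Summing over $d\le M$ prime to $N$,
$$\frac{2\pi}i\sum_d\frac{\mu(d)}d\hat S(d^{-1})=\sum_{x\in H,\ |x|<N/2}\frac1x\sum_{d\mid x,\ d\le M}\mu(d)+O(fM/N).$$
The terms with $|x|\le M$ contribute $1$. Each other term is $O(|x|^{-1/2})$. Grouping them by the prime-to-$p$ part of $x$, they contribute $O(\nu M^{-1/2})+o(1)\le\frac12$ if $C$ is large. So $|\hat S|\gg1/\log M$ on some coset of $H$ in $\Z_N^*$. Its element $m_0$ of least absolute value satisfies $|\hat S(m_0)|\ll f/|m_0|$.
\end{proof}

\begin{lem}\label{riesz}
Let $C\subset H$, $N'\mid N$ and $u\in\Z$. Suppose the $c\in C$ have distinct nonzero integer lifts $\tilde c\equiv uc\pmod{N'}$, and the nonzero differences of $\{0\}\cup\{\tilde c\}$ have at most $k$ distinct $p$-adic valuations. Let $U\ge1$ be an integer with $Y=2p^U\max|\tilde c|<N'$. Then
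$$U|C|^{1/2}\ll k^2t\cL^3.$$
Here $\cL^3$ may be replaced by $\Lambda^3$ if $N'=N$, if $\nu$ and $|\cS|/L$ are at most $\cL^{O(1)}$, and if $|u|,f^2Y\le N^\delta$ with $\delta=1/(4\Lambda^2)$.
\end{lem}

\begin{proof}
Choose greedily $T\subset[0,U)\cap\Z$ with $|T|\ge U/k^2$ so that the translates by $T$ of the set of valuations are disjoint. Comparing valuations, the sumset $\sum_{x\in T}p^x(C\cup\{0\})$ is direct modulo $N$. Put
$$K_x^\pm(a)=\tfrac12\Big|1\pm i|C|^{-1/2}\sum_{c\in C}e(m_0p^xca/N)\Big|^2 .$$
For $0\le z\le1$ the product $\prod_x(1+z(K_x^\pm-1))=\sum_jw^\pm_jz^j$ is nonnegative and has mean $1$. So $\sum_j\E(Sw_j^\pm)z^j$ is bounded by $t$ on $[0,1]$. The two linear coefficients differ by $2|T||C|^{1/2}|\hat S(m_0)|$.

Define $K_x$ with $1$ in place of $\pm i$. The Fourier coefficients of $w_j^\pm$ are dominated by those of $\prod K_x$, a nonnegative function of mean $1$. So they are at most $1$, and $f^{O(j)}$ of them are nonzero. By \eqref{wiener}, $\E(Sw_j^\pm)\ll jf\cL$. Lemmas \ref{markov} and \ref{coef} give the first bound.

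Under the further hypotheses, each frequency $m$ of $w_j^\pm$, $j\ge1$, has $um$ congruent to a nonzero integer of size at most $N^\delta$. There are $O(N^{2\delta})$ such $m$. If $h\notin\cS$, then $mh$ is not congruent to an integer of size at most $N^{3\delta}$. So these $h$ contribute $O(fN^{-\delta})$, and $\E(Sw_j^\pm)\ll j|\cS|\cL$. The same two lemmas give the second bound.
\end{proof}

For $N'\mid N$ let $\sigma(N')$ be the number of $h\in H$ with $h\equiv1\pmod{N'}$.

\begin{lem}\label{height}
\begin{enumerate}
\item If $N'\ge N^{4/5}$, then $\sigma(N')\ll\cL^3$. Each fraction belongs to $O(\cL^6)$ elements of $\cS$.
\item If $h\in H$ and $vh\equiv u\pmod N$ with $0<|u|,|v|\le N^{1/\Lambda^{14}}$, then $u/v$ is a power of $p$. In particular $\rho\ge L/\Lambda^{14}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{par}(3), $-1$ is not a power of $p$ modulo $N'$. The analogue of $S$ modulo $N'$ is bounded by $t/(2\sigma(N'))$. The proof of the first bound in Lemma~\ref{riesz} therefore applies modulo $N'$, with $t/\sigma(N')$ for $t$. Take $C=\{1\}$ and $U=\lfloor L/2\rfloor$. Two elements with the same fraction then have a quotient of order $O(\cL^3)$ in the cyclic group $H$.

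(2) Let $k=\lceil10\Lambda\rceil$. If $\nu>3^k$, there are $k$ multiplicatively dissociated fractions prime to $p$. Let $C$ consist of the $2^k$ corresponding subset products, lifted by clearing denominators. Quotients $x$ of these products with distinct positive values of $v_p(x-1)$ are multiplicatively dissociated. If there are $k'$ of them, then $2^{k'}\le(2k'+1)^k$, so $k'\ll k^2$. Lemma~\ref{riesz} with $U=\lfloor L/2\rfloor$ gives $2^{k/2}\ll k^4\cL^3$, which is false. Hence $\nu\ll\cL^{11}$ and $|\cS|\ll L\cL^{17}$.

We may now assume $p\nmid uv$. Lemma~\ref{par}(3) excludes $u/v=-1$. If $u/v\ne1$, let $X=\lceil\Lambda^{11}\rceil$ and $C=\{h^i:0\le i<X\}$, with lifts $u^iv^{X-i}$. Their differences have $O(\log X)$ valuations. The second bound of Lemma~\ref{riesz}, with $U=\lfloor L/8\Lambda^2\rfloor$, gives $X^{1/2}\ll\Lambda^5\log^2X$, which is false.
\end{proof}

\subsection{Boxes}

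A {\it $(k,R)$-box}, where $R\ge3$, is a set $\{\sum_{i\le k}c_i\tau_i:c_i\in\Z,\ |c_i|\le R\}$. A dissociated subset of size $d$ satisfies $2^d\le(2dR+1)^k$, so $d\ll k^2\log R$. In particular the elements of a box have $O(k^2\log R)$ valuations at any prime. Call sets $C_1,\ldots,C_m\subset H$ {\it separated} if no element of any $C_i$ is a signed sum of at most $f^4$ elements of the other sets. In all signed sums repetitions are allowed.

\begin{lem}\label{box}
There is an absolute constant $c_1\ge1$ with the following properties.
\begin{enumerate}
\item If $C_1,\ldots,C_m$ are separated and $|C_i|\ge X\ge1$, then $mX^{1/c_1}\le L\cL^{c_1}$.
\item Let $C\subset H$, $N'\mid N$, $N'\ge N^\eta$ and $\gcd(u,N')\le R$. If $uC$ lies in a $(k,R)$-box modulo $N'$, then $|C|\le(k\cL\log R/\eta)^{c_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (2) put $\Xi=k\cL\log R/\eta$. By \eqref{fL} we may assume $\Xi\le L^{1/10}$. By Dirichlet's theorem, some $0<w\le N'^{1/10}$ multiplies all generators to residues of size at most $2N'^{1-1/10k}$. So the residues $wuC$ lift to a box of integers. Lemma~\ref{riesz} with $U=\lfloor\eta L/20k\rfloor$ shows that there are $\Xi^{O(1)}$ of them. Thus
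\begin{equation}\label{prebox}
|C|\le\Xi^{O(1)}\sigma(N''),\qquad N''=N'/\gcd(wu,N')\ge N'^{4/5}.
\end{equation}
By Lemma~\ref{height}(1), this proves (2) when $N'=N$. A set lies in the box generated by a maximal dissociated subset. So every $C\subset H$ has a dissociated subset of size at least $|C|^c/\cL$, with $c>0$ absolute.

We turn to (1). For a set $U$ of at most $f$ residues, let $P$ be the law of $\sum_{u\in U}c_uu$, with $c_u$ independent and uniform in $[0,f^3)\cap\Z$. The function $y\mapsto\sum_x\sqrt{P(x)P(x+y)}$ is the Fourier transform of a symmetric probability measure $\mu_U$. It lies in $[0,1]$, is at least $1-f^{-3}$ on $U$, and is supported on at most $(2f^3)^f$ signed sums of at most $f^4$ elements of $U$.

Put $S_0=S*\mu_{m_0H}$. Then $|S_0|\le t/2$, and $\sum|\hat S_0|\ll f^3$ by \eqref{wiener}. Let $\mu_i=\mu_U$ for $U=m_0\bigcup_{j\ne i}C_j$, and let $A_i$ be the convolution of $S_0$, $\delta_0-\mu_i$ and all $\mu_j$ with $j\ne i$. For a set $I$ of indices, convolve $S_0$ with all $\mu_i+z1_I(i)(\delta_0-\mu_i)$ and apply Lemma~\ref{markov} in $z$. This gives $\sum_{i\in I}A_i(a)\ll t\cL^2$ for all $I$ and $a$. Hence $\sum_i\|A_i\|_1\ll L\cL^2$.

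On $m_0C_i$ we have $\hat A_i=(1+o(1))\hat S(m_0)$, and $|A_i|\le t$. Test $A_i$ against the characters of a dissociated subset of $m_0C_i$ of size $d$, using H\"older's inequality and Theorem~\ref{cl}(3) with exponent $\cL$. We get $\|A_i\|_1\gg d^{1/2}\cL^{-3/2}$, which proves (1).

Finally let $K$ be the kernel of $H$ modulo $N''$, and $g=\lceil\log_2(3f^4)\rceil$. The sets $p^{gi}K$ with $i\ge0$ and $p^{g(i+1)}\le N''$ are separated, as one sees modulo $N''$. So (1) gives $\sigma(N'')\le(\cL/\eta)^{O(1)}$, and \eqref{prebox} gives (2).
\end{proof}

\begin{lem}\label{ratio}
Let $E$ be a $(k,R)$-box of integers. Let $\mathcal X$ be the set of $x\in H$ satisfying a congruence $\alpha x\equiv\beta\pmod{N_x}$ with $\alpha,\beta\in E$, $N_x\mid N$ and $N_x/\gcd(\alpha,N_x)\ge N^\eta$. Then $|\mathcal X|\le(k\cL\log R/\eta)^{O(k)}$.
\end{lem}

\begin{proof}
Give weight $\log\ell$ to each triple $(\ell,v,e)$ in which $\ell$ is prime, $\ell^e\mid N$, and $v<e$ is the $\ell$-adic valuation of an element of $E$. Say that $x$ owns the triple if $v=v_\ell(\alpha)$ and $\ell^e\mid N_x$. The total weight is $O(k^2\log R\log N)$, and $x$ owns weight between $\eta\log N$ and $\log N$. By convexity there is $\mu\gg\eta/(k^2\log R)$ such that $m$ random elements $x_i\in\mathcal X$ own common weight at least $\frac12\mu^m\log N$ with probability at least $\frac12\mu^m$. Since $H$ is cyclic, the products $\prod x_i^{a_i}$, $0\le a_i<A$, fail to be distinct with probability at most $A(2A)^m/|\mathcal X|$. So if $|\mathcal X|>2A(2A/\mu)^m$, we can choose the $x_i$ with large common weight and distinct products.

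The common triples give an integer $u$ and a divisor $N'\ge N^{\mu^m/2}$ of $N$ such that $\alpha_i=u\alpha_i'$, $\beta_i=u\beta_i'$, $\gcd(\alpha_i',N')=1$ and $\alpha_i'x_i\equiv\beta_i'\pmod{N'}$. Choose a basis among the coefficient vectors of the $\alpha_i,\beta_i$. By Cramer's rule, there is $0<c\le(kR)^k$ such that all $c\alpha_i',c\beta_i'$ lie in one $(k,(kR)^k)$-box. After multiplication by $\prod(c\alpha_i')^A$, our products lie modulo $N'$ in a box with $(Am+1)^k$ generators. Lemma~\ref{box}(2) gives
$$A^m\le\big((2Am)^{k+1}k^2\cL\mu^{-m}\log R\big)^{O(1)}.$$
This fails if $m$ is a large constant times $k$ and $A$ is a large constant power of $k\cL\log R/\eta$.
\end{proof}

\subsection{Free systems}

Let $\mathcal R$ be $\Z_N$, or a product of rings $\Z_{N'}$ with $N'\mid N$, and let $\Omega\ge4$ be smaller than the moduli. A {\it system} consists of elements $y_i\in\mathcal R$ with integer lengths $W_i\ge1$. Put $R_i=\Omega p^{W_i-1}$. The system is {\it free} if $\sum c_iy_i=0$ has only the trivial solution with $|c_i|\le\Omega^3R_i$.

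For a free system, let $\cH$ be the set of $h\in H$ satisfying a relation
\begin{equation}\label{rel}
bh=\sum v_iy_i,\qquad1\le b\le\Omega,\quad|v_i|\le R_i.
\end{equation}
We take $b=b_h$ minimal, and call $I_h=\{i:v_i\ne0\}$ the {\it support} of $h$. For a small $\eps>0$, let $u_i$ be independent random variables with density $(\sin\pi x/\pi x)^2$ translated by $2/\eps$. They lie in $[1,4/\eps]$ with probability at least $1-\eps$, and $\E e(\xi u_i)=0$ for $|\xi|\ge1$. Put $g_h(\sigma)=\E\psi(\sigma\sum v_iu_i/R_i)$. Then
\begin{equation}\label{neg}
g_h(\sigma)\le-\tfrac12+5\eps\quad\text{if $I_h=\{i\}$ and $0<\sigma v_i/R_i\le\eps^2$.}
\end{equation}

\begin{lem}\label{model}
For a free system, $z\in[0,1]$, $\sigma\ge1$, and positive integers $d,M$ with $dM\le\Omega$,
$$\Big|\sum_{h\in\cH}\frac{\gcd(b_h,d)}{b_h}\,z^{|I_h|}\,g_h\Big(\frac{\sigma d}{\gcd(b_h,d)}\Big)\Big|\le\frac t2+O(f/M).$$
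\end{lem}

\begin{proof}
Independently for each $i$, let $x_i$ be $\sigma u_i/R_i$ with probability $z$, and uniform on $[0,1]$ otherwise. Its density $K_i$ modulo $1$ is a trigonometric polynomial of degree at most $R_i$. By freeness, $\prod K_i(\chi(y_i))$ is a probability density on the homomorphisms $\chi:\mathcal R\to\R/\Z$. Each $\sum_h\psi(\chi(dh))$ is a value of $S$, so it suffices to compute $\E\psi(\chi(dh))$ within $O(1/M)$.

By Theorem~\ref{cl}(2), if two random points of $\R/\Z$ have the same Fourier coefficients up to order $M'$, and one has density at most $B$, then their means of $\psi$ differ by at most $B/M'$. If $h\notin\cH$, compare $\chi(dh)$ with a uniform point, taking $M'=M$.

If $h\in\cH$, put $\alpha=\max|v_i|/R_i$ and $M'=\lceil\Omega M/\alpha\rceil$. Compare $\chi(dh)$ with $d(\sum v_ix_i+U)/b$, where $U$ is uniform modulo $b$. This point has density $O(\Omega/\alpha)$, and its mean of $\psi$ is the stated summand. Suppose $ldh=\sum v_i'y_i$ with $|l|\le M'$ and $|v_i'|\le R_i$. Then $ldv_i=bv_i'$ by freeness, and $b\mid ld$ by minimality of $b$. So the Fourier coefficients agree up to order $M'$.
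\end{proof}

Now fix $\Omega=\exp(\cL^{12})$, and assume $\eps\ge1/\cL$. A free system in $\Z_N$ is {\it admissible} if all $y_i\in H$, and either $\cL^{19}\le W_i\le\exp(\Lambda^{40})$ for all $i$, or $\log p\ge\cL^{13}$ and $W_i=1$ for all $i$.

The basic example is the {\it window} of size $U\le L$. Here $W_i=W=\lceil\cL^{19}\rceil$ and $y_i=p^{iW'}$, where $W'=W+\lceil\log_2(4\Omega^4)\rceil$ and $0\le i\le U/W'-1$. If $|I_h|\ge2$, then \eqref{rel} reads
\begin{equation}\label{wrel}
bp^e\equiv Q=\sum v_ip^{e_i}\pmod N,\qquad|Q|\le p^U,\quad0\le e_i\le U.
\end{equation}
The prime-to-$p$ part of $Q$ exceeds $\Omega$, so $|Q/b|$ is not a power of $p$.

\begin{prop}\label{short}
Let $c_2$ be a large absolute constant.
\begin{enumerate}
\item If $U=t+c_2\eps L\le L$, there is a relation \eqref{wrel} with at least $2$ and at most $\eps^{-1}\log(\kappa/\eps)$ terms.
\item Let $\eps=\Lambda^{-15}$. There are integers $J=\Lambda^{O(1)}$ and $d_0\le\exp(3\cL^5)$ such that, for every admissible system with $\sum W_i\ge(1-3\eps)L$, at least $\eps L$ elements $h\in\cH$ have $b_h\mid d_0$ and $2\le|I_h|\le J$.
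\end{enumerate}
\end{prop}

\begin{proof}
Take $M=f^2$ and $z=1-\eps$. Terms with $b_h>M$ will contribute $o(1)$. Suppose $b_h\le M$ and $I_h=\{i\}$. By Lemma~\ref{height}, $v_i/b=p^x$, and each $(i,x)$ arises from $O(\cL^6)$ elements $h$. If $x<W_i$ and $\sigma\le\exp(2\cL^{11})$, then \eqref{neg} applies. The $h$ with $x\ge W_i$ number $O(W_i/\cL)$, and there are none if $p>\Omega$. The $W_i$ elements $y_ip^x$, $0\le x<W_i$, have $b=1$. So the one-point supports contribute at most $-(\frac12-O(\eps))\sum W_i$ to the sum in Lemma~\ref{model} with $d=\sigma=1$. For the window in (1) it follows that $\sum_{|I_h|\ge2}z^{|I_h|}\ge\eps L$, which proves (1).

For (2), let $k=\lceil\cL^4\rceil$ and $d_0=\prod_{\ell\le k}\ell^{\lfloor\log_\ell M\rfloor}$, the product being over primes. Consider the $h$ with $b_h\mid d_0$ and $|I_h|\le\cL^2$. Call $i$ {\it heavy} if it lies in at least $X=\exp(2c_1\Lambda^{40})$ of their supports. Select each heavy index with probability $1/(2\cL^2)$. For a selected $i$, let $C_i$ consist of those $h$ whose support contains $i$ and no other selected index. These sets are separated, by freeness, and $|C_i|\ge X/4$ with probability at least $\frac13$. By Lemma~\ref{box}(1), the heavy indices have total length $o(\eps L)$. Delete them. With $J=\lceil2\eps^{-1}\log X\rceil$ we then have
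\begin{equation}\label{long}
\sum_{b_h\mid d_0,\ |I_h|>J}z^{|I_h|}\le fz^{\cL^2}+Xz^J\sum W_i=o\Big(\eps\sum W_i\Big).
\end{equation}

It remains to remove the other denominators. Let $\log\sigma$ be normal with mean $\cL^{11}$ and standard deviation $\cL^{10}$, and let $\omega$ be the law of $\sigma$. For $x\in[0,k]$, let $d$ be the product of a random set of primes $\ell\in(k,M]$, each taken with probability $x/(\ell-1)$. The mean of the sum in Lemma~\ref{model} is the polynomial
$$P(x)=\sum_{h\in\cH}z^{|I_h|}\frac{(1+x)^{j_h}}{b_h}\int g_h\,d\omega_{h,x},\qquad\omega_{h,x}=\prod_{\ell\nmid b_h}\Big(1+x\frac{T_\ell-1}{\ell-1}\Big)\omega.$$
Here $\ell$ runs over the primes in $(k,M]$, $j_h$ is the number of them dividing $b_h$, and $T_\ell$ is dilation by $\ell$. The hypotheses of Lemma~\ref{model} fail with probability $O(f^{-2})$. So $|P|\le t/2+o(1)$ on $[0,k]$.

The $j$-th derivative of the density of $\log\sigma$ has $L^1$ norm at most $\sqrt{j!}\,\cL^{-10j}$, and $\sum\log\ell/(\ell-1)\ll\cL$. Hence $\|\omega_{h,x}-\omega\|\ll\cL^{-5}$ for complex $|x|\le k$. As $|1+x|^{j_h}\le b_h$, we get $|P|\le f$ on that disc. Lemma~\ref{markov}, applied to $P(kx)$, gives $P(-1)=P(0)+O(t/\cL^2)$.

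At $x=-1$, the only surviving terms with $b_h\le M$ are those with $b_h\mid d_0$. By the first paragraph and \eqref{long}, the number of $h$ asked for in (2) is at least $(\frac12-O(\eps))L-t/2$. This exceeds $\eps L$, since $L-t>\rho\ge\Lambda\eps L$.
\end{proof}

\section{Finiteness of the sporadic pairs}

We obtain a contradiction in each of three ranges of $\kappa$.

\subsection{The case $f\to\infty$ with $\kappa\ge\exp(\cL^{1/3})$}

In this subsection $\eps=\Lambda^{-15}$, and $J$ and $b=d_0$ are as in Proposition~\ref{short}(2). A quantity is {\it tame} if it is at most $\exp(\Lambda^{O(1)})$, and {\it moderate} if it is at most $\exp(\cL^{o(1)})$. Put
$$R=\exp(\exp(\Lambda^{41})),\qquad m=\lceil(J\log R)^3\rceil,\qquad\Phi=Rf^{5m+2}.$$
For $V\subset\Z_N$, let $p^{\dim V}$ be the number of signed sums of at most $p^2\Phi$ elements of $V$. This dimension is subadditive and invariant under multiplication by $H$. A $(k,R)$-box has dimension $O(k\log\Phi)$. Write $[V]=\{cv:v\in V,\ |c|\le R\}$.

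First we turn a single relation into large subsets of $H$ of small dimension.

\begin{lem}\label{folner}
For every moderate integer $K\ge2$ there is a nonempty $A\subset H$ with $\dim[A]\le|A|/K$, whose product sets satisfy $\log|A^k|\le\Lambda^{c_3}\log K$ for $k\le\cL$. Here $c_3$ is absolute.
\end{lem}

\begin{proof}
Proposition~\ref{short}(2), for the window of size $L$, gives a relation \eqref{wrel} with at most $J$ terms. Let $K'=4K$. Choose $1\le w\le K'$ with $we\equiv e'\pmod f$ and $|e'|\le f/K'$. Then $G=Q^w-b_h^wp^{e'}$ is a nonzero multiple of $N$ in $\Z[1/p]$.

Let $\Sigma_0$ consist of $0$, $e'$ and the sums of $w$ exponents $e_i$. Let $\Sigma=\Sigma_0+\{0,\ldots,wW_0\}$, where $W_0$ is a sufficiently large tame integer. Since $\kappa$ is not moderate, $\Sigma$ has diameter at most $2f/K'$. Its sumsets satisfy $|l\Sigma|\le(3lwW_0)^{J+2}$. So some $l\le(K'wW_0J)^2$ has $|(l+1)\Sigma|\le(1+1/K')|l\Sigma|$. Averaging over intervals of $f$ consecutive integers, we find one whose intersection $B$ with $l\Sigma$ is nonempty and has $|B+\Sigma|\le(1+1/K)|B|$. Put $A=\{p^x:x\in B\}$. Then $|A|=|B|$, and the bound on $|A^k|$ holds.

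Represent each residue counted by $\dim[A]$ as $\sum_{x\in B}c_xp^x$ with $|c_x|\le p^2\Phi R$. Add to it each number $G\sum_{x\in B}d_xp^x$ with $0\le d_x<p$. We get $p^{\dim[A]+|B|}$ distinct numbers. Each is a combination of the $p^x$, $x\in B+\Sigma_0$, with coefficients at most $p^{wW_0-2}$. The terms in a maximal interval of $B+\Sigma$ of size $y$ have at most $p^y$ possible sums. Hence $\dim[A]+|B|\le|B+\Sigma|$.
\end{proof}

\begin{lem}\label{frozen}
Suppose $\Sigma\subset\Z_N$ has at most $p^e$ sums of at most $p^2f$ elements. The $z$ such that $wz\in\Sigma$ for at least $f/100$ elements $w\in H$ generate a subgroup of order at most $p^{200e}$.
\end{lem}

\begin{proof}
Choose such elements $z_1,z_2,\ldots$ generating the subgroup, with $z_i$ of order $o_i\ge2$ modulo its predecessors. Let $l_i=\max(1,\lfloor\log_po_i\rfloor)$. For some $w_i\in H$, at least $l_i/100$ of the elements $w_ip^xz_i$, $0\le x<l_i$, lie in $\Sigma$. The combinations of all these elements, with coefficients in $[0,\min(p,o_i))$, are distinct. There are at least $\prod o_i^{1/200}$ of them.
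\end{proof}

Fix $2\le j\le J$. A {\it family} is a set $\cF$ of tuples $y=(1,y_2,\ldots,y_j)\in H^j$, each equipped with one relation
$$bh=\sum_{l=1}^jv_ly_l,\qquad h\in H,\quad0<|v_l|\le R.$$
We call $h$ the {\it apex} of $y$. The family is {\it $a$-thin} if there is a subgroup $Z\le\Z_N$ of order at most $N^{e^{-a}}$ such that, for all but $\kappa^{j-1}e^{-a}$ members, some nonempty subsum of $\sum v_ly_l$ lies in $Z$. An {\it $(s,\Gamma)$-cluster} is a set of $s$ members that agree outside one coordinate $i$, and whose $i$-th coordinates lie in one set $x\Gamma$ with $x\in H$.

\begin{lem}\label{nocluster}
Let $s$ and $e^a$ be moderate, $a\ge1$. There is a set $\Gamma\subset H$ containing $1$, with $|\Gamma^{\lfloor\cL\rfloor}|$ moderate, such that every family without $(s,\Gamma)$-clusters is $a$-thin.
\end{lem}

\begin{proof}
Put $P=j^22^j$, $\eta=e^{-a}/(10^3Pj\cL)$ and
$$D=(mj\log\Phi/\eta)^2,\qquad\delta=D^{-2c_1^2},\qquad D_1=s(PD/\delta)^4.$$
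Define $a_0=a+j\log D_1$, $\Delta_u=5\Lambda^{c_3}a_u$ and $a_{u+1}=a_u+j(\Delta_u+2j)$. For $0\le u\le\log_2j$ we have $a_u\le a_0\exp(O(\log^2\Lambda))=\cL^{o(1)}$. Let $A_u$ be given by Lemma~\ref{folner} for $K_u=\lceil e^{2a_u}\rceil$, and put $\Gamma=\bigcup_uA_uA_u^{-1}$.

Let $\cF$ have no cluster, and let $|\cF|>\kappa^{j-1}e^{-a}$. It suffices to find a subgroup of order at most $N^\eta$ containing a subsum for $|\cF|/(800P)$ members. Indeed we can then remove those members and repeat, at most $800Pj\cL$ times. Suppose there is no such subgroup.

\smallskip
\noindent{\it Step 1: choice of coordinates.} For $T\subset\{2,\ldots,j\}$, a {\it $T$-class} is a maximal set of members agreeing outside $T$. Let $n_y(T)$ be the size of the $T$-class of $y$, and put
$$\phi_y(T)=|T|\log(\kappa D_1)-\log n_y(T).$$
The mean over $y$ of $n_y(T)n_y(T')/(n_y(T\cap T')n_y(T\cup T'))$ is at most $1$, as one sees by summing over pairs of classes. So at least half of the members satisfy, for all $T,T'$,
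$$\phi_y(T\cap T')+\phi_y(T\cup T')\le\phi_y(T)+\phi_y(T')+2j.$$
We claim that each such $y$ has $u\le\log_2j$, a set $T$ and $i\in T$ such that, for all nonempty $T'\subset T$,
\begin{equation}\label{steep}
\phi_y(T)\le a_u,\qquad\phi_y(T')\ge\phi_y(T),\qquad\phi_y(T')\ge\phi_y(T)+\Delta_u\ \text{ if }i\notin T'.
\end{equation}
Start with $u=0$ and $\{2,\ldots,j\}$. Let $T$ minimize $\phi_y$ among the nonempty subsets of the current set. If no $i$ works, each $i\in T$ has a nonempty $T_i\subset T\setminus\{i\}$ with $\phi_y(T_i)<\phi_y(T)+\Delta_u$. Either some $|T_i|\le|T|/2$, or we intersect the $T_i$ successively until the size first drops to at most $|T|/2$. Either way we get a nonempty set of at most half the size with $\phi_y\le a_{u+1}$, and we continue with it. This proves the claim.

Fix $(u,T,i)$ serving at least $|\cF|/2P$ members, and write $A=A_u$, $K=K_u$. The members it serves in one $T$-class form a {\it link}. Discard the links filling less than $1/4P$ of their class. Split each remaining link into {\it pieces}. Each apex of frequency at least $\delta^2$ in the link gives a piece of the first kind. The other members form a piece of the second kind, which is discarded if its frequency is below $\delta$. At least $|\cF|/8P$ members remain.

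Put $z(y)=\sum_{l\in T}v_ly_l$ in a piece of the first kind, and $z(y)=\sum_{l\notin T}v_ly_l$ in a piece of the second kind. In each piece all $z(y)$ lie in one $(j+1,R)$-box.

\smallskip
\noindent{\it Step 2: a random set of small dimension.} For $l\in T$ choose independent random sets $B_l\subset H$, including each element independently with probability $\beta_l$. Here $\beta_l=1/(D\kappa)$ for $l\ne i$, and $\beta_i=K/(|A|D\kappa)$. Put $V=[AB_i]\cup\bigcup_{l\ne i}[B_l]$. Then $\E\dim V\ll jL\log\Phi/D$.

Given $w\in H$, say that $y$ is {\it caught} if $wy_i\in AB_i$ and $wy_l\in B_l$ for $l\in T\setminus\{i\}$. We claim that a set of frequency at least $\delta^3$ in a link contains a caught member with probability at least $0.99$. Count the pairs $(y,x)$, with $y$ in the set and $x\in A$, such that $wy_i/x\in B_i$ and $wy_l\in B_l$ for the other $l\in T$. The variance divided by the squared mean is at most
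$$\sum_{\emptyset\ne I\subset T}\pi_I\prod_{l\in I}\beta_l^{-1},$$
where $\pi_I$ is the probability that two random pairs give the same points in the coordinates $I$. By \eqref{steep}, the term for $I$ is at most $4P\delta^{-3}(D/D_1)^{|I|}$ times
$$1\ \text{ if }i\notin I,\qquad|A|^2e^{-\Delta_u}\ \text{ if }i\in I\ne T,\qquad se^{a_u}/K\ \text{ if }I=T.$$
In the second case we used that $y_i'\in y_iAA^{-1}$ has at most $|A|^2$ values, and in the third that there is no cluster. All three factors are at most $1$. The claim follows from Chebyshev's inequality.

\smallskip
\noindent{\it Step 3: separated sets.} A {\it slot} is a random piece, chosen with probability proportional to its size, together with a uniform $w\in H$. Its box is $w$ times the box of the piece. Let $n_0=\lfloor L/D\rfloor$. Let $U_1,\ldots,U_m$ be independent copies of the union of $V$ and the boxes of $n_0-1$ independent slots. Put $\Sigma_0=\{0\}$, and let $\Sigma_x$ consist of the signed sums of at most $f^5$ elements of $\Sigma_{x-1}\cup U_x$. Let $\Sigma_x'$ consist of the signed sums of at most $m$ elements of $\Sigma_x$.

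Take one more slot, with box $E$. Elements of $E\cap\Sigma_x\setminus\Sigma'_{x-1}$ for different $x$ are dissociated, so there are at most $m/100$ such $x$. We can therefore fix $x$ such that
\begin{equation}\label{stable}
E\cap\Sigma_x\subset\Sigma'_{x-1}
\end{equation}
with probability at least $0.99$.

With probability $1-o(1)$ we have $\dim\bigcup U_l\le\eta L/200$. Then Lemma~\ref{frozen} and our supposition show that $wz(y)\in\Sigma'_{x-1}$ for at most $1/50$ of the pairs $(y,w)$. So with probability at least $0.95$, half of the members of the extra slot have $wz(y)\notin\Sigma'_{x-1}$. The set of these members is independent of $U_x$, and we apply Step 2 to it with the copy of $V$ in $U_x$.

In a piece of the first kind, a caught member has $wz(y)\in\Sigma_x$, contrary to \eqref{stable}. In a piece of the second kind, these members contain at least $1/(8\delta)$ groups with disjoint sets of apexes, each of frequency at least $\delta^2$ in the link. With probability at least $0.98$, half of the groups contain a caught member. Altogether, with probability at least $0.9$, the slot is of the second kind and has at least $1/(16\delta)$ elements $wh$, where $h$ is the apex of a caught member with $wz(y)\notin\Sigma_x$.

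By symmetry among the extra slot and those of $U_x$, there is an outcome in which $n_0/2$ slots have this property relative to the others. Their sets of elements $wh$ are separated, because $bwh$ is $wz(y)$ plus at most $j$ elements of $V$. This contradicts Lemma~\ref{box}(1) and the choice of $\delta$.
\end{proof}

\begin{prop}\label{thin}
If $e^a$ is moderate and $a\ge1$, every family $\cF$ is $a$-thin.
\end{prop}

\begin{proof}
Let $s_0$ be the bound in Lemma~\ref{ratio} for $(2j+2,(jR)^{j+1})$-boxes and $\eta=\frac13$. Choose a tame integer $s_1>\max(s_0,(2j)^{c_1})$ and put $s=\lceil s_0\rceil s_1^2$. Take $\Gamma$ from Lemma~\ref{nocluster} for $s$ and $a+1$. In a cluster, at most $s_0$ members share an apex, by Lemma~\ref{ratio} applied to $y_i$. So a cluster has at least $s_1^2$ apexes.

Let $\Pi$ be a product of $k\le\cL$ sets, each consisting of $s_1$ apexes of some cluster, with $|\Pi|=s_1^k$ and $k$ maximal. Then $b^k\Pi$ lies in a $(j^k|\Gamma^k|,(jR)^k)$-box. Lemma~\ref{box}(2) gives $k=\cL^{o(1)}$, so $|\Pi|$ is moderate. By maximality, no cluster has $s_1$ apexes with all quotients outside $\Pi\Pi^{-1}$. Hence every cluster has a member $y$, with apex $h$, and $s_1$ members with distinct apexes $\gamma_\nu h$, $\gamma_\nu\in\Pi\Pi^{-1}$. Their relations are
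$$b\gamma_\nu h=\sum_{l\ne i}v_{\nu l}y_l+v_{\nu i}x_\nu y_i,\qquad x_\nu\in\Gamma\Gamma^{-1}.$$

Choose a basis, indexed by $\mu$, among the vectors $(v_{\nu l})_{l\ne i}$, and eliminate the $y_l$ with $l\ne i$ by Cramer's rule. We get $b\alpha_\nu h=\beta_\nu y_i$, where $\alpha_\nu=c\gamma_\nu-\sum_\mu c_{\nu\mu}\gamma_\mu$ with $c\ne0$, and $\beta_\nu$ is a combination of $x_\nu$ and the $x_\mu$. If every $\alpha_\nu$ had additive order at most $N^{1/2}$, Lemma~\ref{ratio} would allow only $s_0$ values $\gamma_\nu$. So some $b\alpha_\nu$ has order at least $N^{1/3}$. Apply Lemma~\ref{ratio} to each choice of $2j$ generators from $\Pi\Pi^{-1}\cup\Gamma\Gamma^{-1}$. It shows that $h/y_i$ lies in a set $\Theta$ of moderate size, independent of the cluster.

The members with $h/y_i\notin\Theta$ for all $i$ therefore contain no cluster, and form an $(a+1)$-thin family. Put $a'=a+\log(4j(|\Theta|+1))$. Fix $i$ and $\theta\in\Theta$, and consider the members with $h=\theta y_i$. They satisfy
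$$\sum_{l\ne i}v_ly_l+(v_i-b\theta)y_i=0.$$
At most one value of $v_i$ makes the order of $v_i-b\theta$ at most $N^{e^{-a'}}$. The members with this value have a subsum in the subgroup generated by $v_i-b\theta$. Among the others, Lemma~\ref{ratio} shows that a moderate number at most agree outside any one coordinate. So they form an $a'$-thin family, by Lemma~\ref{nocluster} with a larger $s$. Adding up all the subgroups and exceptions completes the proof.
\end{proof}

We now construct an admissible system with too few short relations. Fix $j$ and lengths $W_1,\ldots,W_j\le\exp(\Lambda^{40})$, all equal to $1$ if $\log p\ge\cL^{13}$. Then $bR_l\le R$. Consider the free tuples $(1,y_2,\ldots,y_j)\in H^j$ with these lengths, and their relations $bh=\sum v_ly_l$ with $0<|v_l|\le bR_l$. The tuple and $h$ determine the $v_l$, and a tuple has a tame number of apexes by Lemma~\ref{box}(2). So all these relations, for all $j\le J$ and all lengths, fall into a tame number of families. Apply Proposition~\ref{thin} to each, with $a=\exp(\log^2\Lambda)$, and let $Z$ be the sum of the subgroups. Then $N_0=N/|Z|\ge N^{1-\eps}$.

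If $\log p\ge\cL^{13}$, put $W_i=\omega_i=1$. Otherwise put
$$W_i=\Big\lfloor\frac{\eps^2L}{100(i+L\exp(-\Lambda^{40}))}\Big\rfloor,\qquad\omega_i=\lceil10W_i/\eps\rceil.$$
Use $i=1,2,\ldots$ as long as $\sum W_i\le(1-2\eps)L$. The total length is at least $(1-3\eps)L$, and in the second case $\exp(\Lambda^{39})\le W_i\le\exp(\Lambda^{40})$. Choose each $y_i$ in turn uniformly among the elements of $H$ that keep the system free modulo $N_0$.

There are always at least $\eps f/2$ choices. To see this, fix $y\in H$, let $u=\lceil L/\omega_i\rceil$, and suppose $g$ of the elements $yp^{l\omega_i}$, $0\le l<u$, are allowed. Every residue modulo $N_0$ is a combination of these $u$ elements with coefficients in $[0,p^{\omega_i})$. Reduce the coefficient of each forbidden element by means of its relation with the earlier $y_l$. Counting the results gives
$$(1-\eps)L\le\omega_ig+u\log_p(\Omega^3R_i)+\sum_{l<i}\big(\omega_i+\log_p(3u\Omega^3R_l)\big).$$
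The last two terms total at most $(1-2\eps)L+\eps L/4$. Hence $g\ge\eps u/2$, and we average over $y$.

Thus any $j$ of the $y_i$ take prescribed values with probability at most $(2/\eps f)^j$. By freeness modulo $N_0$, no relation counted in Proposition~\ref{short}(2) has a subsum in $Z$. So the expected number of these relations is at most a tame multiple of
$$\sum_{j\le J}L^j(2/\eps f)^j\,f\,\kappa^{j-1}e^{-a}=Le^{-a}\sum_{j\le J}(2/\eps)^j.$$
It is therefore $o(\eps L)$, contrary to Proposition~\ref{short}(2).

\subsection{The case $\kappa\to\infty$ with $\kappa<\exp(\cL^{1/3})$}

The two remaining cases use simultaneous approximation and a resultant, an idea familiar from work on multiplicative orders such as \cite{CKSZ}. For an integer $1\le m\le f$, write $f=am+\delta$ with $0\le\delta<m$, and put $X=p^a$. Then $N$ divides $p^\delta X^m-1$.

\begin{lem}\label{res}
Let $N'\mid N$ and $bp^{e_0}\equiv Q=\sum_{i\ge1}v_ip^{e_i}\pmod{N'}$, where $bQ\ne0$ and $0\le e_i\le f$. Suppose $|me_i/f-\beta_i|\le\eta<\frac12$ with $\beta_i\in\Z$, for all $i\ge0$. Let $g$ be the primitive greatest common divisor of $p^\delta x^m-1$ and
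$$P(x)=bp^{e_0-a\beta_0}x^{\beta_0}-\sum_{i\ge1}v_ip^{e_i-a\beta_i}x^{\beta_i}.$$
Then $N'/\gcd(N',g(X))\le p^{2\eta f}\big(p^{3\delta}(|b|+\sum|v_i|)\big)^m$. If $|Q/b|$ is not a power of $p$, then $\deg g\le2\max_{i,l\ge1}(\beta_i-\beta_l)$.
\end{lem}

\begin{proof}
We have $|e_i-a\beta_i|\le\eta f/m+\delta$. Clear the denominators of $P$ by a power of $p$. The cofactor $g'=(p^\delta x^m-1)/g$ is prime to $P$, and $N'/\gcd(N',g(X))$ divides both $g'(X)$ and $P(X)$. So it divides their resultant, which satisfies the stated bound.

Let $\tilde Q(x)$ be the sum over $i\ge1$ in $P$. At the roots of $g$, which lie on a circle, $|\tilde Q|^2$ takes a single value. On that circle $|\tilde Q|^2$ is a nonconstant trigonometric polynomial unless $\tilde Q$ is a monomial, and this gives the degree bound. If $\tilde Q$ is a monomial and $g$ has a root, then the rational number $|Q/b|$ is a rational power of $p$, hence a power of $p$.
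\end{proof}

Assume $\kappa\to\infty$ and $\kappa<\exp(\cL^{1/3})$. Apply Proposition~\ref{short}(1) with $\eps=\rho/(c_2L)$. By \eqref{basic} and Lemma~\ref{height}, the relation has at most $\min(\kappa^3,\cL^{2/5})$ terms. Dirichlet's theorem gives $m\le\min(\exp(\kappa^4),\exp(\cL^{3/4}))$ for which Lemma~\ref{res} applies with $\eta=1/(100\kappa)$. Thus
$$\deg g\le3m/\kappa,\qquad\gcd(N,g(X))\ge N^{0.97}.$$

Put $m_1=\gcd(m,f)$, $m_2=m/m_1$ and $\delta_2=\delta/m_1$, so that $\gcd(m_2,\delta_2)=1$. For a root $\xi$ of $g$, the number $\zeta=p^{\delta_2}\xi^{m_2}$ is a root of unity of some order $d\mid m_1$. Let $k=[\Q(\xi):\Q(\zeta)]$. Taking the norm of $\xi$ and its squared modulus shows $p^{2k\delta_2/m_2}\in\Q(\zeta)$. A real radical in an abelian field has rational square, so $m_2\mid4k$. Hence the orders $d$ that occur satisfy $\sum\varphi(d)f/m_1\le12L$.

Put $N_d=\gcd(N,\Phi_d(p^{f/m_1}))$, where $\Phi_d$ is the cyclotomic polynomial. Keep only those $d$ with $\log_pN_d\ge\varphi(d)f/(1000m_1)$. Let $M=\lceil\kappa^2\rceil$. Replace $N_d$ by $N_d/\gcd(N_d,M!)$ as long as this decreases the order of $\langle-1,p\rangle$ modulo $N_d$. This changes $\log_pN_d$ by $f^{o(1)}$. Two of the $N_d$ have greatest common divisor at most $m_1$, so their least common multiple exceeds $N^{0.9}$. If $f_d$ is the least $e>0$ with $p^e\equiv\pm1\pmod{N_d}$, then $f_d\mid df/m_1$. Therefore
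\begin{equation}\label{dense}
\log_pN_d=f^{1-o(1)},\qquad\frac{\log_pN_d}{f_d}\gg\frac{\varphi(d)}d\gg\frac1{\log\kappa}.
\end{equation}
By Lemma~\ref{par}(3), $-1$ is not a power of $p$ modulo the least common multiple. After renaming, one of the following holds.
\begin{enumerate}
\item[(i)] $-1$ is not a power of $p$ modulo $N_1$.
\item[(ii)] $p^{f_i}\equiv-1\pmod{N_i}$ for $i=1,2$, and $v_2(f_1)<v_2(f_2)$.
\end{enumerate}

We use Lemma~\ref{model} with $\eps=1/100$, $d=\sigma=1$, and all lengths $W=2\lceil\cL^{19}\rceil$. It gives a polynomial in $z$ that is bounded by $t$ on $[0,1]$ and has coefficients at most $f$. By Lemma~\ref{markov}, its coefficients of $z$ and $z^2$ are $O(L\log^4\kappa)$. Terms with $b_h>M$ contribute $O(L/\kappa)$, and we ignore them.

Put $L_i=\log_pN_i$. Suppose $bh\equiv vp^x\pmod{N_i}$ with $b\le M$ and $|v|\le\Omega p^{W-1}$. Then $v/b=\pm p^w$, since otherwise products of powers of $hp^{-x}$ and $p$ would give $\gg L_i^2/W$ distinct elements of $H$. So $h\equiv\pm p^{x+w}$ modulo $N_i/\gcd(N_i,M!)$, and hence modulo $N_i$. Here $w$ lies within $O(\cL^{12})$ of $[0,W)$.

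In case (i), take $\mathcal R=\Z_{N_1}$ and the system of the $p^x$ with $4W\mid x$ and $0\le x<L_1/2$. All signs are positive, and each $(x,w)$ with $0\le w<W$ arises from $f/f_1$ elements $h$. By \eqref{neg} and \eqref{dense}, the coefficient of $z$ has size $\gg f/\log\kappa$.

In case (ii), take $\mathcal R=\Z_{N_1}\times\Z_{N_2}$. Put $f_0=\gcd(f_1,f_2)=f^{1-o(1)}$ and $u=\frac14\min(f_0,L_1,L_2)$. Use the elements $(p^x,0)$ and $(0,p^{x'})$ with $0\le x<L_1/2$, $0\le x'<L_2/2$ and
$$x\equiv4Wl,\qquad x'\equiv4Wl'+W/2\pmod{2f_0},\qquad0\le l,l'<u/4W.$$
An element $h=p^e$ with a two-point support has $e\equiv x+w\pmod{f_1}$ and $e\equiv x'+w'\pmod{f_2}$. Reducing modulo $f_0$ gives $l=l'$ and $w=w'+W/2$. As $2f_0\mid f_2$, we get $2f_0\mid e-x-w$. Since $f_1/f_0$ is odd, $h\equiv+p^{x+w}\pmod{N_1}$. The first coordinate dominates in $g_h$, so $g_h(1)\le-\frac14$ for $W/2\le w<W$, and then $b_h=1$. Only $O(\cL^{12})$ other values of $w$ occur. Each such $(x,x',w)$ arises from $ff_0/(f_1f_2)$ elements $h$. So the coefficient of $z^2$ has size
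$$\gg\frac uW\cdot\frac{L_1}{f_0}\cdot\frac{L_2}{f_0}\cdot W\cdot\frac{ff_0}{f_1f_2}\gg\frac f{\log^3\kappa}.$$
In both cases $\kappa\ll\log^7\kappa$, a contradiction.

\subsection{The case of bounded $\kappa$}

In this subsection $f$ is either constant or tends to infinity. By \eqref{basic} we may assume $t/f\to\tau$ and $\rho/f\to\varrho$, with $0<\varrho\le\tau$. Call a rational number {\it small} if its numerator and denominator are $N^{o(1)}$. The integer $m$ of Lemma~\ref{res} will be fixed, with $m=f$ if $f$ is constant. Then $p^\delta$ is small.

{\it Polynomial} will mean a polynomial of bounded degree with small coefficients. One of degree $d$ has absolute value $X^dN^{o(1)}$ at $X$. Division with remainder gives:
\begin{equation}\label{div}
\text{if $A(X)/B(X)$ has small denominator, then $B$ divides $A$.}
\end{equation}

\begin{lem}\label{sparse}
There is a relation $bp^{e_0}\equiv Q=\sum v_ip^{e_i}\pmod N$ with boundedly many terms, small integers $b,v_i$, and $0\le e_i\le t+o(f)$ for $i\ge1$, such that $|Q/b|$ is not a power of $p$.
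\end{lem}

\begin{proof}
If $f$ is constant, then $p\to\infty$. Take $\Omega=M=\lfloor\log p\rfloor$, and $y_i=p^i$, $W_i=1$ for $0\le i\le t$. This system is free, since $\varrho>0$. Apply Lemma~\ref{model} with $z=\sigma=d=1$ and $\eps=1/(20f)$. The elements $y_i$ contribute at most $-t/2-\frac14$. Any other $h$ for which $Q/b$ is a power of $p$ contributes at most $o(1)$, by \eqref{neg} or because $b>\eps^2\Omega$. So there is a further relation, and Lemma~\ref{par}(3) shows that $-Q/b$ is not a power of $p$ either.

Let $f\to\infty$. Consider the prime-to-$p$ parts $\gamma$ of the fractions $Q/b$ in all relations \eqref{wrel} with $|Q|\le nr^{1/2}$. The numbers $\gamma p^i$, $0\le i<\rho/4$, represent distinct elements of $H$. So there are boundedly many $\gamma$, and they form finitely many sequences. We may assume that for each of them $\log|\gamma|/\log N$ converges, and that the least number of terms in a relation giving it is constant or tends to infinity.

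By Proposition~\ref{short}(1), for each small fixed $\eps$ one of these sequences has boundedly many terms and $|\gamma|\le nN^{c_2\eps}$. So one has boundedly many terms and $|\gamma|\le nN^{o(1)}$. In its relation, merge the terms whose exponents differ by $o(f)$, omit zero terms, and divide by the lowest power $p^{e_i}$.
\end{proof}

\begin{lem}\label{multiple}
For a suitable fixed $m$, with $m\tau\in\Z$ if $\tau$ is rational, there is an integer polynomial $g$ dividing $p^\delta x^m-1$ over $\Q$, with $\deg g\le2\lfloor m\tau\rfloor$ and $N\mid g(X)$.
\end{lem}

\begin{proof}
In Lemma~\ref{sparse} take $0\le e_0<f$, and let $e_i/f\to\alpha_i$. Group the terms by the classes of $\alpha_i$ modulo $\Q$. Let $Q_0$ be the sum of the terms of $Q$ in the class of $\alpha_0$.

Given a small $\eta>0$, apply Lemma~\ref{res} with a fixed $m$ divisible by the denominators of the rational differences $\alpha_i-\alpha_l$. The exponents $e_i-a\beta_i$ differ by $o(f)$ within a class, and by $\gg f$ between classes. At a root of $p^\delta x^m-1$ a polynomial is zero or has modulus $N^{o(1)}$, as one sees by taking norms. So each class in $P$ vanishes separately at the roots of $g$. Hence $bp^{e_0}\equiv Q_0$ modulo a divisor of $N$ of index at most $p^{2\eta f}N^{o(1)}$. As $\eta$ is arbitrary, this holds modulo a divisor $N'$ of small index.

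In particular $Q_0\ne0$, and $Q\equiv Q_0\pmod{N'}$. Both numbers are at most $nN^{o(1)}$, so $Q=Q_0$. After division by the lowest power in $Q_0$, all the limits $\alpha_i$ are rational. Let $m$ be a common denominator of these, and of $\tau$ if it is rational. Apply Lemma~\ref{res} with $\eta=o(1)$, and multiply $g$ by a small integer.
\end{proof}

We finish with a continued fraction argument, related to Lenstra's treatment of divisors in residue classes \cite{Le}. Put $k=\lfloor m\tau\rfloor$, $Y=n/X^k$, $g(X)=cN$ and $c'=cr^2Y$. Then $c'$ has small denominator, and Lemma~\ref{par}(2) gives
$$(r-1)g(X)-c'X^k=-c,\qquad|c|\le X^kN^{o(1)}/r.$$
Let $d=\lfloor m\varrho\rfloor$. By linear algebra there are coprime polynomials $A_1\ne0$ and $B_1$ with $\deg A_1\le d$ and $\deg(A_1g-B_1x^k)<k-d$. Then
$$\Delta=(r-1)B_1(X)-c'A_1(X)\ll N^{o(1)}\big(|A_1(X)|/r+r/X^{d+1}\big),$$
so $\Delta$ is small. Choose polynomials with $A_2B_1-B_2A_1=1$ and $\deg A_2\le\deg A_1$. Then
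$$(r-1,\,c')=\Delta\,(A_2(X),B_2(X))+\Delta'\,(A_1(X),B_1(X)),$$
where $\Delta'$ has small denominator. If $\Delta\ne0$, then $|A_1(X)|\ge rN^{-o(1)}$, so $\Delta'$ is small.

In either case $(r-1,c')=w(A(X),B(X))$ for polynomials $A,B$ and a rational $w$, and $w$ is small if $\gcd(r-1,c)$ is small. Thus $r^2Y=c'/c$ is the value at $X$ of $B/(Bx^k-Ag)$, which is a polynomial by \eqref{div}. So
$$r^2n-1=F(X)$$
for a polynomial $F\equiv-1\pmod{x^k}$. We claim that $k=m\tau$ and $\varrho=\tau$.

Suppose first that $\gcd(f,t)=o(f)$. Then $\gcd(n-1,p^f-1)$ is small, and so are $\gcd(r-1,c)$ and $w$. By \eqref{div}, $r$, $n$ and $N$ are values at $X$ of polynomials $r(x)$, $n(x)$ and $N(x)$. Hence $k=m\tau$ and $n(x)=Yx^k$. Moreover $N(x)$ divides $p^\delta x^m-1$, and $r(\xi)^2Y\xi^k=1$ at each of its $m(\tau+\varrho)$ roots. Since $r$ is not a power of $p$, $r(x)$ is not a monomial. As in Lemma~\ref{res}, we get $\tau+\varrho\le2\varrho$.

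Otherwise we may assume $t/f=\tau$ exactly. Then $k=m\tau$ and $Y=p^{\delta\tau}$. By \eqref{div}, $F$ divides $(p^\delta x^m-1)(Yx^k-1)$, so all its roots lie on the circle $|x|=p^{-\delta/m}$. Thus the real polynomial $F$ is self-reciprocal with respect to this circle. Its leading coefficient is therefore a power of $p$, and the next $k-1$ coefficients vanish. So for some integer $u$,
$$r^2=p^un+O(N^{o(1)}r^2/n).$$
If $2\varrho<\tau$, this makes $r^2$ a power of $p$. Hence $2\varrho\ge\tau$ and $u\ge-o(f)$. Now $(r^2-1)-p^u(n-1)$ is $r-1$ times a number with small denominator, and it is $O(N^{o(1)}r^2/n)$. If $\varrho<\tau$, it vanishes. Then $u>0$, since $p\nmid n-1$ and $r^2\ne n$, and $N=\lambda(p^un+1)$. Lemma~\ref{par}(3) gives $p^un\le r\sqrt n<p^{u/2}n$, which is absurd. This proves the claim.

It follows that $\lambda=(n-1)/(r-1)$ is small. Lemma~\ref{par}(2) gives $\lambda N=(n+\lambda)^2-n$. By \eqref{div}, $(Yx^k+\lambda)^2-Yx^k$ divides $p^\delta x^m-1$. So the roots of $y^2+(2\lambda-1)y+\lambda^2$, which are nonreal and have modulus $\lambda$, are $\lambda$ times roots of unity. Hence $(2\lambda-1)/\lambda$ is an algebraic integer, and $\lambda=1$. But then $r=n$ is a power of $p$. This contradiction completes the proof of Theorem~\ref{main}. \qed

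\begin{thebibliography}{99}

\bibitem{AL} Y. Aubry, P. Langevin, On the semiprimitivity of cyclic codes, in: {\it Algebraic Geometry and its Applications}, World Scientific, 2008.

\bibitem{BMW} L. D. Baumert, W. H. Mills, R. L. Ward, Uniform cyclotomy, {\it J. Number Theory} {\bf 14} (1982), 67--82.

\bibitem{BB} J. Bell, J. Bober, Bounded step functions and factorial ratio sequences, arXiv:0710.3459.

\bibitem{BEW} B. C. Berndt, R. J. Evans, K. S. Williams, {\it Gauss and Jacobi Sums}, Wiley, 1998.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen, A. Neumaier, {\it Distance-Regular Graphs}, Springer, 1989.

\bibitem{CKSZ} M.-C. Chang, B. Kerr, I. E. Shparlinski, U. Zannier, Elements of large order on varieties over prime finite fields, {\it J. Th\'eor. Nombres Bordeaux} {\bf 26} (2014).

\bibitem{vD} E. R. van Dam, Strongly regular decompositions of the complete graph, {\it J. Algebraic Combin.} {\bf 17} (2003), 181--201.

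\bibitem{Da} H. Davenport, On some infinite series involving arithmetical functions (II), {\it Quart. J. Math.} {\bf 8} (1937), 313--320.

\bibitem{FHLX} T. Feng, H. D. L. Hollmann, W. Li, Q. Xiang, The permutation automorphism groups of irreducible cyclic codes, arXiv:2603.01904.

\bibitem{FWX} T. Feng, F. Wu, Q. Xiang, Pseudocyclic and non-amorphic fusion schemes of the cyclotomic association schemes, {\it Des. Codes Cryptogr.} {\bf 65} (2012).

\bibitem{IM} T. Ikuta, A. Munemasa, Pseudocyclic association schemes and strongly regular graphs, {\it European J. Combin.} {\bf 31} (2010).

\bibitem{Le} H. W. Lenstra, Jr., Divisors in residue classes, {\it Math. Comp.} {\bf 42} (1984), 331--340.

\bibitem{Me} J.-F. M\'ela, Mesures $\eps$-idempotentes de norme born\'ee, {\it Studia Math.} {\bf 72} (1982), 131--149.

\bibitem{MWX} K. Momihara, Q. Wang, Q. Xiang, Cyclotomy, difference sets, sequences with low correlation, strongly regular graphs, and related geometric substructures, arXiv:1809.03007.

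\bibitem{PV} R. A. Podest\'a, D. E. Videla, The spectral relation between irreducible cyclic codes and generalized Paley graphs, arXiv:2609.28546.

\bibitem{Pr} E. Prange, The use of information sets in decoding cyclic codes, {\it IRE Trans. Inform. Theory} {\bf 8} (1962), 5--9.

\bibitem{Ru} W. Rudin, Trigonometric series with gaps, {\it J. Math. Mech.} {\bf 9} (1960), 203--227; see also T. Tao, V. Vu, {\it Additive Combinatorics}, Cambridge, 2006, Section 4.5.

\bibitem{SW} B. Schmidt, C. White, All two-weight irreducible cyclic codes?, {\it Finite Fields Appl.} {\bf 8} (2002), 1--17.

\bibitem{Va} J. D. Vaaler, Some extremal functions in Fourier analysis, {\it Bull. Amer. Math. Soc.} {\bf 12} (1985), 183--216.

\end{thebibliography}

\end{document}
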